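\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmBound}{Theorem~\ref{thm:bound}}
\newtheorem*{thmLinear}{Theorem~\ref{thm:linear}}
\newtheorem*{thmCone}{Theorem~\ref{thm:cone}}
\newtheorem*{corModels}{Corollary~\ref{cor:models}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\upshape(\roman*)}}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\CK}{\mathcal K}
\newcommand{\CX}{\mathcal X}
\newcommand{\CW}{\mathcal W}
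\newcommand{\h}{\mathrm H}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Nef}{\mathrm{Nef}}
\newcommand{\Amp}{\mathrm{Amp}}
\newcommand{\Mov}{\mathrm{Mov}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\PsAut}{\mathrm{PsAut}}
\newcommand{\Def}{\mathrm{Def}^{\mathrm{lt}}}

\begin{document}

\title[Walls and the cone conjecture]{Primitive symplectic varieties: Explicit bounds for walls and the cone conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Beauville--Bogomolov--Fujiki square of the extremal rays of a $\BQ$-factorial terminal primitive symplectic variety by an explicit expression in its dimension, its Fujiki constant and its lattice. The singularities do not enter the bound, and the second Betti number is arbitrary. The bound comes from an integral intersection number on the graph of a flop. As an application, we prove Morrison's cone conjecture for every projective primitive symplectic variety. The proofs use neither ergodic theory nor a global Torelli theorem.
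\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background: Cones of K3 surfaces}
Let $S$ be a projective K3 surface. By adjunction, an irreducible curve of negative square on $S$ has square $-2$. The nef cone is therefore cut out of the positive cone by hyperplanes orthogonal to lattice vectors of bounded square. Sterk \cite{Sterk} combined this fact with the Torelli theorem to show that the nef cone is rational polyhedral up to automorphisms.

Morrison \cite{Morrison} conjectured the same conclusion in higher dimensions, and Kawamata \cite{Kaw97} gave a version which allows singularities. For a closed convex cone $\CK$ in a real vector space with a lattice, write $\CK^+$ for the convex hull of the rational points of $\CK$. Let $X$ be a projective variety with canonical singularities and trivial canonical class. In Morrison's form, the \emph{cone conjecture} says that $\Aut(X)$ acts on $\Nef(X)^+$ with a rational polyhedral fundamental domain. If $X$ is $\BQ$-factorial, it makes the same prediction for the group $\PsAut(X)$ of pseudo-automorphisms and the cone $\Mov(X)^+$, where $\Mov(X)$ is the closed movable cone.

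In this paper we replace both ingredients of Sterk's proof by arguments which work for all projective primitive symplectic varieties.

\subsection{Primitive symplectic varieties}
A normal compact Kähler variety $X$ is \emph{primitive symplectic} if $\h^1(X,\mathcal O_X)=0$ and the holomorphic two-forms on its smooth locus are the multiples of one symplectic form, which extends to a resolution of $X$. The class contains hyper-Kähler manifolds, their birational contractions, and the symplectic factors in the singular Beauville--Bogomolov decomposition. We call $X$ \emph{minimal} if it is projective, $\BQ$-factorial and terminal.

Let $\dim X=2n$. The group $\Lambda_X=\h^2(X,\BZ)/\text{torsion}$ carries the Beauville--Bogomolov--Fujiki form $q$, an indivisible integral symmetric bilinear form of signature $(3,b_2(X)-3)$. There is a positive rational number $c_X$, the \emph{Fujiki constant}, with
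\begin{equation}\label{eq:fujiki}
\int_X\alpha^{2n}=c_X\,(2n-1)!!\,q(\alpha)^n\qquad(\alpha\in\Lambda_X).
\end{equation}
If $d_1\mid d_2\mid d_3\mid\cdots$ are the elementary divisors of a Gram matrix of $q$, we put $d_X=d_3$. Classes of curves lie in the dual lattice $\Lambda_X^\vee\subset\Lambda_X\otimes\BQ$. A \emph{wall class} of a projective $X$ is a primitive element $R\in\Lambda_X^\vee$ with $q(R)<0$ which spans an extremal ray of the Mori cone $\NE(X)$.

\subsection{An explicit bound}
Our first result takes the place of the adjunction formula.

\begin{thmBound}
Let $X$ be a minimal primitive symplectic variety of dimension $2n$. Every wall class $R$ of $X$ satisfies
\[
-q(R)\le 2^n\,n!\,c_X\,(2d_X)^{n-1}.
\]
\end{thmBound}

The right hand side is invariant under locally trivial deformations. It involves no multiplicities, indices or other invariants of the singularities, although the curves in the ray may lie inside the singular locus.

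The main case is that of a small contraction, with flop $X^+$. Take a nef class $A$ on $X$, a nef class $L$ on $X^+$, and an ample class $H$ on the contracted variety. A monomial in $A$, $L$ and $H$ can be evaluated on $X$, where \eqref{eq:fujiki} computes it, and on the graph of the flop, where it is non-negative. For one particular monomial, the difference of the two values is a positive constant times powers of $A\cdot R$, $-L\cdot R$ and $q(H)$. Since the graph is an integral cycle, this constant cannot be small. After a deformation, $A$ and $L$ can be taken almost isotropic, and the resulting inequality bounds $q(R)$.

Under a mild condition on the lattice, the same argument gives a bound which is linear in the dimension. For $c_X=1$ this is the correct order of growth.

\begin{thmLinear}
Let $X$ be a minimal primitive symplectic variety of dimension $2n$ such that $\Lambda_X$ contains $U^{\oplus2}$. Every wall class $R$ of $X$ satisfies
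\[
-q(R)\le 2n\max(1,\sqrt{c_X}).
\]
\end{thmLinear}

\subsection{The cone conjecture}
The global Torelli theorem for singular symplectic varieties \cite{BL} assumes $b_2\ge5$. We use instead that a polarised Hodge structure is shared by only finitely many polarised varieties. Together with Theorem~\ref{thm:bound} this suffices.

\begin{thmCone}
Let $X$ be a projective primitive symplectic variety.
\begin{enumerate}
\item The group $\Aut(X)$ acts on $\Nef(X)^+$ with a rational polyhedral fundamental domain.
\item If $X$ is $\BQ$-factorial, then $\PsAut(X)$ acts on $\Mov(X)^+$ with a rational polyhedral fundamental domain.
\end{enumerate}
\end{thmCone}

\begin{corModels}
A projective primitive symplectic variety is birational to only finitely many minimal primitive symplectic varieties, up to isomorphism.
\end{corModels}

Kawamata's form of the conjecture uses the effective classes in the two cones. It requires in addition that rational nef classes of square zero are effective. We do not address this question.

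\subsection{Related work}
Hassett and Tschinkel \cite{HT} proposed that the squares of wall classes on hyper-Kähler manifolds are bounded in each deformation type, and they proved this for divisorial rays. For $\mathrm{K3}^{[n]}$-type the sharp bound is $-q(R)\le(n+3)/2$ \cite{BHT,Mongardi}. Markman \cite{Markman} treated the movable cone of a hyper-Kähler manifold. Markman--Yoshioka \cite{MY} and Amerik--Verbitsky \cite{AV15} showed that boundedness of the walls then implies the conjecture for the nef cone. Amerik and Verbitsky \cite{AV17,AV20} proved boundedness for manifolds with $b_2\ge5$ by homogeneous dynamics. Manifolds of Picard number two were treated by Oguiso \cite{Oguiso}.

The closest earlier result is due to Lehn, Mongardi and Pacienza \cite{LMP}. They prove boundedness and the cone conjecture for minimal primitive symplectic varieties with $b_2\ge5$. Like that of Amerik--Verbitsky, their proof of boundedness is by contradiction and gives no value for the bound. Theorem~\ref{thm:bound} supplies a value and removes the condition on $b_2$. In Theorem~\ref{thm:cone}, the passage from minimal varieties to arbitrary ones is formal. The cases which cannot be deduced from \cite{LMP} are those where a $\BQ$-factorial terminalisation has $b_2=4$. Such varieties occur among the orbifolds in \cite{Menet}.

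Section~\ref{sec:cone} follows \cite{MY} in subdividing a polyhedral cone along walls. The use of the period map to prove finiteness statements, as in Section~\ref{sec:finite}, appears in \cite{Szendroi,Huybrechts}.

\subsection{Structure of the paper}
Section~\ref{sec:rec} collects the results we quote. In Section~\ref{sec:flop} we deform a flop until both nef cones are almost as large as possible, and in Section~\ref{sec:bound} we prove the bound. Sections~\ref{sec:finite} and \ref{sec:cone} contain the proof of the cone conjecture. The linear bound and two examples are given in Section~\ref{sec:linear}.

\subsection{Notation}
The ground field is $\BC$. We write $q(\alpha)=q(\alpha,\alpha)$, and $\alpha\cdot R=q(\alpha,R)$ if $R$ is a curve class. We put $(2m-1)!!=(2m)!/(2^mm!)$, and $U$ is the hyperbolic plane. The lattice $\NS(X)\subset\Lambda_X$ consists of the classes of type $(1,1)$, which are the classes of line bundles. For projective $X$, the \emph{positive cone} $\CC_X$ is the component of $\{q>0\}\subset\NS(X)_\BR$ containing the ample cone. Fundamental domains refer to the image of a group in $\mathrm{GL}(\NS(X)_\BR)$.

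\section{Recollections}\label{sec:rec}

None of the results in this section has a hypothesis on $b_2$.

\subsection{Deformations}
A primitive symplectic variety has canonical singularities, and $\Lambda_X$ is a pure Hodge structure of weight two with $h^{2,0}=1$. We often use the polarised form of \eqref{eq:fujiki}: the number $\int_X\alpha_1\cdots\alpha_{2n}$ is $c_X$ times the sum of the products $\prod q(\alpha_i,\alpha_j)$ over all partitions of $\{1,\dots,2n\}$ into pairs.

The following is contained in \cite[Secs.~4--6]{BL}. The local triviality in (iii) is due to Namikawa \cite{Namikawa}.

\begin{thm}\label{thm:def}
Let $X$ be a primitive symplectic variety.
\begin{enumerate}
\item There is a universal locally trivial deformation of $X$ over a smooth germ $\Def(X)$. It is topologically trivial, and its fibres are primitive symplectic with the same $q$ and $c_X$. The period map identifies $\Def(X)$ with an open subset of
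\[
\{[\sigma]\in\BP(\Lambda_X\otimes\BC)\mid q(\sigma)=0,\ q(\sigma,\bar\sigma)>0\}.
\]
A line bundle $L$ on $X$ extends over the locus $c_1(L)^\perp$.
\item If $\NS(X)$ contains a class of positive square, then $X$ is projective.
\item If $X$ is minimal, then every small flat deformation of $X$ is locally trivial, and its projective fibres are minimal.
\end{enumerate}
\end{thm}

\subsection{Birational geometry}
We use Kawamata's bound on the length of extremal rays \cite{Kaw91}, \cite[Thm.~3.8.1]{BCHM}: if $(X,\Delta)$ is a projective klt pair, then every $(K_X+\Delta)$-negative extremal ray contains a curve $C$ with $-(K_X+\Delta)\cdot C\le2\dim X$. Here $\Delta$ may have real coefficients.

\begin{lem}\label{lem:nef}
Let $X$ be a minimal primitive symplectic variety.
\begin{enumerate}
\item Every class in $\CC_X$ is big.
\item A class in $\overline{\CC}_X$ is nef if and only if it is non-negative on all wall classes.
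\item The ray of a wall class has a birational contraction $\pi\colon X\to\bar X$ onto a projective primitive symplectic variety. If $\pi$ is small, then its flop $\pi^+\colon X^+\to\bar X$ exists and $X^+$ is minimal.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard. For (i) it suffices to consider a line bundle $L$. A very general deformation of $(X,L)$ has Picard number one and is projective. By semicontinuity, $L$ or $-L$ is big on $X$. The second case is excluded because $L$ has positive degree with respect to an ample class.

Let $x\in\CC_X$ be a class which is not nef. It is represented by an effective $\BR$-divisor $D$, and $(X,\epsilon D)$ is klt for small $\epsilon>0$. The cone theorem gives a rational extremal ray which is negative on $x$. Its orthogonal hyperplane meets $\CC_X$, so it is spanned by a wall class. This proves (ii) for $x\in\CC_X$. For a boundary class, add a small ample class.

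Finally, a wall class is negative on some class in $\CC_X$, hence on an effective divisor $D$. The contraction theorem and the existence of flips \cite{BCHM} for $(X,\epsilon D)$ give (iii).
\end{proof}

A birational map $\phi\colon X\dashrightarrow X'$ of minimal primitive symplectic varieties is an isomorphism in codimension one. Let $p$ and $p'$ be the projections from a common resolution. For $\beta\in\h^2(X',\BQ)$ there is a unique class $\phi^*\beta\in\h^2(X,\BQ)$ such that $p'^*\beta-p^*\phi^*\beta$ is a combination of exceptional divisors \cite[Sec.~12.1]{KM}. On divisors, $\phi^*$ is the proper transform. The proof of \cite[Thm.~6.16]{BL} extends $\phi$ to locally trivial deformations over a disc, as an isomorphism over the punctured disc. Hence $\phi^*$ is a parallel transport operator, which gives the following.

\begin{prop}\label{prop:bir}
The map $\phi^*$ restricts to a Hodge isometry $\Lambda_{X'}\cong\Lambda_X$, and $c_{X'}=c_X$.
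\end{prop}

We also need that contractions deform, see \cite[Prop.~5.22]{BL} and \cite[Sec.~12.1]{KM}.

\begin{prop}\label{prop:contr}
Let $X$ be minimal and let $\pi\colon X\to\bar X$ contract the wall class $R$. Then $\pi^*\h^2(\bar X,\BQ)=R^\perp$. The locus $R^\perp\subset\Def(X)$ is isomorphic to $\Def(\bar X)$, and over it $\pi$ extends to a morphism between the two universal families.
\end{prop}

\subsection{Convex cones}
The following criterion is due to Looijenga \cite[Prop.~4.1, Appl.~4.14]{Looijenga}.

\begin{prop}\label{prop:loo}
Let a linear group $\Gamma$ preserve a lattice and a closed strictly convex cone $\CK$ with non-empty interior. Suppose that the $\Gamma$-translates of a rational polyhedral cone $\Pi\subset\CK$ cover the interior of $\CK$. Then $\Gamma\cdot\Pi=\CK^+$, and $\Gamma$ acts on $\CK^+$ with a rational polyhedral fundamental domain.
\end{prop}

\section{Deforming a flop}\label{sec:flop}

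In this section $X$ is a minimal primitive symplectic variety of dimension $2n$, and $R$ is a wall class whose contraction $\pi$ is small. We identify the lattices of $X$ and of its flop $X^+$ by Proposition~\ref{prop:bir} and call both $\Lambda$. Put
\[
r=\sqrt{-q(R)},\qquad \omega=\frac{R}{q(R)},\qquad u=r\omega .
\]
Then $\omega\cdot R=1$, $u\cdot R=r$ and $q(u)=-1$. The class $\omega$ is $\pi$-ample, and $-\omega$ is $\pi^+$-ample.

\subsection{The family}
Let $S$ be a small ball representing $\Def(\bar X)$. Proposition~\ref{prop:contr}, applied to $\pi$ and to $\pi^+$, gives morphisms $\CX\to\bar\CX\leftarrow\CX^+$ over $S$. We use $\Lambda$ to mark all fibres $X_t$ and $X_t^+$. The period map embeds $S$ as an open subset of the period domain of $R^\perp$.

Relative ampleness is open and fibre dimensions are upper semicontinuous. After shrinking $S$, the following therefore holds for all $t\in S$. The maps $\pi_t$ and $\pi_t^+$ are small projective bimeromorphic morphisms, with relatively ample classes $\omega$ and $-\omega$. They are isomorphisms outside the fibre $B_t$ of a closed analytic subset $\mathcal B\subset\bar\CX$, and
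\begin{equation}\label{eq:dimB}
\dim B_t\le 2n-3 .
\end{equation}
Neither is an isomorphism, since $b_2(\bar X_t)<b_2(X_t)$. We call $t$ \emph{projective} if $\bar X_t$ is projective. In this case $X_t$ and $X_t^+$ are minimal. The next lemma shows that they still differ by a flop.

\begin{lem}\label{lem:marking}
Let $t\in S$ be projective and let $\phi_t\colon X_t\dashrightarrow X_t^+$ be the induced birational map. Then $\phi_t^*$ is the identity of $\Lambda$.
\end{lem}

\begin{proof}
Choose a disc in $S$ through $0$ and $t$. Over this disc, take the closure of $\bar\CX\setminus\mathcal B$ in $\CX\times_S\CX^+$. Its fibres are homologous cycles. The fibre over $z$ consists of the graph of $\phi_z$, with multiplicity one, and of components which map to $B_z$.

Let $\alpha,\beta\in\Lambda$ and $H\in R^\perp$ with $q(H)\ne0$. Integrate the product of $\alpha H^{2n-2}$, taken from $\CX$, with $\beta$, taken from $\CX^+$, over the fibres at $0$ and $t$. As $H$ comes from $\bar\CX$, the additional components contribute nothing by \eqref{eq:dimB}. Thus
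\[
\int_X\alpha\,\beta\,H^{2n-2}=\int_X\alpha\,\phi_t^*(\beta)\,H^{2n-2}.
\]
The left hand side is a non-degenerate pairing in $\alpha$ and $\beta$ by \eqref{eq:fujiki}.
\end{proof}

Now take the closure of $\bar\CX\setminus\mathcal B$ in $\CX\times_S\CX^+$ over all of $S$, and let $\CW$ be a projective resolution of it which is an isomorphism over the smooth locus. The map $\CW\to S$ is smooth over the complement $S^\circ$ of a proper analytic subset, and its fibres are connected. For $t\in S^\circ$ the fibre $W_t$ is thus a common resolution of $X_t$ and $X_t^+$. It is projective if $t$ is. Write
\[
p\colon W_t\to X_t,\qquad p_+\colon W_t\to X_t^+,\qquad f\colon W_t\to\bar X_t
\]
for the projections, and put $a=p^*\omega$ and $b=-p_+^*\omega$.

The next lemma is a variant of Fujiki's relations for classes which stay of Hodge type \cite{Fujiki}.

\begin{lem}\label{lem:fujiki}
Let $t\in S^\circ$ and let $\gamma\in\h^{4n-2i}(W_t,\BQ)$ be a polynomial in $a$, $b$ and the Chern classes of $W_t$. Then the function $H\mapsto\int_{W_t}\gamma\cdot f^*H^i$ on $R^\perp$ is a constant multiple of $q(H)^{i/2}$ if $i$ is even, and is zero if $i$ is odd.
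\end{lem}

\begin{proof}
For $z$ near $t$, the manifold $W_z$ is bimeromorphic to a compact Kähler space, so it has a Hodge decomposition. The class $\gamma$ is of type $(2n-i,2n-i)$ on $W_z$, and $f^*$ respects Hodge types. Hence the function is invariant under the rotations of the positive plane $\langle\operatorname{Re}\sigma_z,\operatorname{Im}\sigma_z\rangle$, where $\sigma_z$ is the period.

These planes fill an open subset of the Grassmannian of planes in $R^\perp_\BR$. Their infinitesimal rotations therefore span $\bigwedge^2R^\perp_\BR=\mathfrak{so}(R^\perp_\BR)$. A polynomial invariant under this Lie algebra is a polynomial in $q$.
\end{proof}

\subsection{Wide nef cones}
On $X$ itself, other walls may be arbitrarily close to $R^\perp$. We move them away by deforming to Picard number two.

\begin{prop}\label{prop:wide}
Let $0<s<1$. There are a projective point $t\in S^\circ$ and an ample class $H\in R^\perp_\BR$ on $\bar X_t$ with $q(H)=1$ such that $H+su$ is nef on $X_t$ and $H-su$ is nef on $X_t^+$.
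\end{prop}

\begin{proof}
The space $R^\perp_\BR$ has three positive directions. At any point of $S$ it therefore contains a $(1,1)$-class of positive square, and every nearby class is of type $(1,1)$ at some nearby point. By Theorem~\ref{thm:def}(ii) there is a projective point $t_0\in S^\circ$. By the stability theorem of Kodaira and Spencer, the manifolds $W_t$ carry a continuous family of Kähler forms $\eta_t$ over a compact neighbourhood $T\subset S^\circ$ of $t_0$.

Choose a non-empty bounded open subset $V$ of $\{H\in R^\perp_\BR\mid q(H)=1\}$, with $V=-V$, such that $H^\perp$ meets the interior of $T$ for every $H\in V$. Infinitely many $H\in V$ span rational lines. For each of them take a very general point $t\in T\cap H^\perp$. Then
\[
\NS(X_t)_\BR=\NS(X_t^+)_\BR=\BR H\oplus\BR u .
\]
This also holds if $b_2(X)=4$, when $T\cap H^\perp$ is finite. The variety $\bar X_t$ is projective of Picard number one. Changing the sign of $H$ if necessary, we may assume that $H$ is ample on $\bar X_t$. We claim that $H+su$ is nef on $X_t$ for all but finitely many of these $H$.

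Fix $s'$ with $s<s'<1$. By Lemma~\ref{lem:nef}(i), the class $H+s'u$ contains an effective $\BR$-divisor $D$ on $X_t$. Lelong's monotonicity formula, applied in finitely many coordinate charts covering $\CW|_T$, gives a constant $M$ with
\[
\operatorname{mult}_w(p^*D)\le M\int_{W_t}p^*(H+s'u)\cdot\eta_t^{2n-1}\qquad(w\in W_t).
\]
The right hand side is bounded, because $V$ is bounded and $T$ is compact. So there is an $\epsilon>0$, independent of $H$ and $t$, such that $\epsilon p^*D$ has multiplicity less than one everywhere. The pair $(W_t,\epsilon p^*D)$ is then klt \cite[Prop.~9.5.13]{Lazarsfeld}. As $X_t$ has canonical singularities, $(X_t,\epsilon D)$ is klt as well.

Suppose that $H+su$ is not nef. The cone $\NE(X_t)$ has two extremal rays. One is spanned by $R$, so $H+su$ is negative on the other. For a class $C$ on the second ray put $x=H\cdot C$ and $y=-u\cdot C$. Then
\[
0\le x<sy,\qquad -D\cdot C=s'y-x>(s'-s)y>0 .
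\]
By Kawamata's bound we can choose $C$ to be a curve with $-\epsilon D\cdot C\le4n$. Then $x$ and $y$ are bounded by $4n/(\epsilon(s'-s))$. Hence $[C]=xH+yu$ lies in a bounded, and thus finite, subset of $\Lambda^\vee$ which is independent of $H$. The classes $R$ and $[C]$ span $\BR H\oplus\BR u$, so only finitely many $H$ occur. This proves the claim.

The same argument applies to $X_t^+$, with $-u$ and $p_+$ in place of $u$ and $p$. Any $H$ outside the two finite sets has the required property.
\end{proof}

\section{The bound for wall classes}\label{sec:bound}

\subsection{A lattice lemma}
The number $d_X$ enters only through the following observation.

\begin{lem}\label{lem:lattice}
Let $R\in\Lambda_X^\vee$ with $q(R)\neq0$, let $m\ge0$, and let $\nu>0$ be a real number such that $\nu\,q(H)^m\in\BZ$ for all $H\in\Lambda_X\cap R^\perp$. Then $\nu\ge(2d_X)^{-m}$.
\end{lem}

\begin{proof}
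Let $\delta$ be the greatest common divisor of the numbers $q(H,H')$ with $H,H'\in\Lambda_X\cap R^\perp$. Extend a basis of this sublattice by one vector to a basis of $\Lambda_X$. Modulo $\delta$, the Gram matrix vanishes outside its last row and column, so its image is generated by two elements. This image is isomorphic to $\bigoplus_i d_i(\BZ/\delta\BZ)$. If $\delta$ did not divide $d_3$, the first three summands would all have order divisible by some prime, which is impossible. Thus $\delta\mid d_X$.

The greatest common divisor $g$ of the values $q(H)$ divides $2\delta$, and $\nu g^m$ is a positive integer.
\end{proof}

\subsection{Small contractions}
We keep the notation of Section~\ref{sec:flop}. The following identity is the centre of the proof.

\begin{prop}\label{prop:identity}
Let $t\in S^\circ$ be projective. There are non-negative integers $m,j,k$ with $m\le n-2$ and $2m+j+k=2n$, and a number $\nu>0$, such that
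\begin{equation}\label{eq:identity}
\begin{split}
\int_{X_t}H^{2m}A^jL^k-\int_{W_t}p^*(H^{2m}A^j)&\cdot p_+^*L^k\\
&=\nu\,q(H)^m\,(A\cdot R)^j\,(-L\cdot R)^k
\end{split}
\end{equation}
for all $H\in R^\perp_\BR$ and all $A,L\in\Lambda_\BR$. Moreover, $\nu\ge(2d_X)^{-m}$.
\end{prop}

\begin{proof}
All classes involved come from the normalisation $\Gamma$ of the graph of $\phi_t$. We compute on $\Gamma$ and keep the names $p,p_+,f,a,b$. The classes $a$ and $b$ are $f$-nef. Their sum is $f$-ample, because $\Gamma$ is finite over its image in $X_t\times X_t^+$.

Let $D$ be a $\BQ$-divisor of class $\omega$ on $X_t$ and let $D^+$ be its proper transform on $X_t^+$. By Lemma~\ref{lem:marking}, the $\BQ$-Cartier divisor $F=p_+^*D^+-p^*D$ has class $-(a+b)$. It is supported over $B_t$, and it is effective by the negativity lemma. It is non-zero, as $-F$ is $f$-ample and $f$ is not finite. Let $e$ be the dimension of $f(\operatorname{Supp}F)$. For $0\le i\le 2n-1-e$ and $H\in R^\perp_\BR$ put
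\[
\epsilon_i(H)=F\cdot f^*H^e\cdot a^i\,b^{2n-1-e-i}.
\]

Suppose that $H$ is ample on $\bar X_t$. Then $F\cdot f^*H^e$ is represented by a non-zero effective cycle contained in finitely many fibres of $f$. Hence all $\epsilon_i(H)$ are non-negative. Expanding $(a+b)^{2n-1-e}$ shows that one of them is positive. By Lemma~\ref{lem:fujiki}, the number $e=2m$ is even and
\[
\epsilon_i(H)=\nu_i\,q(H)^m\qquad\text{for all }H\in R^\perp_\BR,
\]
with constants $\nu_i\ge0$ which are not all zero. From \eqref{eq:dimB} we get $m\le n-2$. Let $j$ be the largest index with $\nu_j>0$, and put $\nu=\nu_j$ and $k=2n-2m-j\ge1$.

Write $x=A\cdot R$ and $y=-L\cdot R$. The classes $A-x\omega$ and $L+y\omega$ lie in $R^\perp_\BR$, so they come from $\bar X_t$. Thus $p^*L-p_+^*L=yF$, and the left hand side of \eqref{eq:identity} equals
\[
y\sum_{i=0}^{k-1}F\cdot f^*H^{2m}\cdot (p^*A)^j\,(p^*L)^i\,(p_+^*L)^{k-1-i}.
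\]
A product of $2m+1$ classes from $\h^2(\bar X_t,\BR)$ restricts to zero on $f(\operatorname{Supp}F)$. We may therefore replace $p^*A$, $p^*L$ and $p_+^*L$ by $xa$, $-ya$ and $yb$. The sum becomes
\[
x^jy^k\sum_{i=0}^{k-1}(-1)^i\epsilon_{j+i}(H)=\nu\,q(H)^m\,x^jy^k
\]
by the choice of $j$. This proves \eqref{eq:identity}.

Since $R$ is primitive in $\Lambda^\vee$, there is a class $A\in\Lambda$, not necessarily algebraic, with $A\cdot R=1$. Take $L=-A$ and $H\in\Lambda\cap R^\perp$. These classes are integral both on $X_t$ and on $X_t^+$, so both integrals in \eqref{eq:identity} are integers. Hence $\nu\,q(H)^m\in\BZ$, and Lemma~\ref{lem:lattice} applies.
\end{proof}

We state the resulting inequality for arbitrary lower bounds on $\nu$, since these will be improved in Section~\ref{sec:linear}.

\begin{prop}\label{prop:small}
Let $\theta_0,\dots,\theta_{n-2}$ be positive numbers such that $\nu\ge\theta_m$ in Proposition~\ref{prop:identity} for every projective $t\in S^\circ$. Then for some $m\le n-2$,
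\[
\theta_m\,(-q(R))^{n-m}\le 2^n\,n!\,c_X\cdot4^{-m}\binom{2m}{m}.
\]
\end{prop}

\begin{proof}
Let $0<s<1$ and take $t$ and $H$ from Proposition~\ref{prop:wide}. Apply \eqref{eq:identity} with $A=H+su$ and $L=H-su$. The integral over $W_t$ is a product of nef classes, so it is non-negative. Since $A\cdot R=-L\cdot R=sr$, we obtain
\[
\theta_m\,(sr)^{2n-2m}\le\int_X H^{2m}(H+su)^j(H-su)^k .
\]
By \eqref{eq:fujiki}, the right hand side is a polynomial in $s$ which depends only on $c_X$ and $(m,j,k)$. Let $s$ tend to $1$ along a sequence on which $(m,j,k)$ is constant.

The classes $e_\pm=H\pm u$ are isotropic with $q(e_+,e_-)=2$. Hence $\int_Xe_+^ie_-^{2n-i}$ equals $2^nn!\,c_X$ for $i=n$ and vanishes otherwise. As $H=(e_++e_-)/2$, the limit of the right hand side is
\[
\int_XH^{2m}e_+^je_-^k=2^n\,n!\,c_X\cdot4^{-m}\binom{2m}{n-j}.
\]
It remains to note that $\binom{2m}{n-j}\le\binom{2m}{m}$.
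\end{proof}

\subsection{Divisorial contractions}
Here no deformation is needed. The argument is close to that of \cite[Sec.~2]{HT}, except that the exceptional divisor need not be Cartier.

\begin{prop}\label{prop:div}
Let $X$ be minimal and let $R$ be a wall class with divisorial contraction. Then $-q(R)\le2\,(2n-3)!!\,c_X\,(2d_X)^{n-1}$.
\end{prop}

\begin{proof}
Let $E$ be the exceptional prime divisor. For $H\in R^\perp$ we have $\int_EH^{2n-1}=0$, so $q(E,H)=0$ by \eqref{eq:fujiki}. Thus $[E]=\lambda R$, and $\lambda>0$ because $E\cdot R<0$. Choose $A\in\Lambda_X$ with $A\cdot R=1$. For $H\in\Lambda_X\cap R^\perp$ the number
\[
\int_EH^{2n-2}A=\lambda\,(2n-3)!!\,c_X\,q(H)^{n-1}
\]
is an integer. Lemma~\ref{lem:lattice} gives $\lambda^{-1}\le(2n-3)!!\,c_X(2d_X)^{n-1}$. The formula also shows that $\dim\pi(E)=2n-2$.

Let $\Sigma\subset X$ be the preimage of the intersection of $2n-2$ general very ample divisors on $\bar X$. Terminal varieties are smooth in codimension two. By Bertini's theorem $\Sigma$ is a smooth surface, and $E|_\Sigma$ is a non-empty reduced curve contracted by $\pi$. A component $C$ of this curve has $K_\Sigma\cdot C=0$, so $C^2=-2$ and $E\cdot C\ge-2$. As $[C]$ is a positive integral multiple of $R$, we conclude that $-\lambda\,q(R)\le2$.
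\end{proof}

\subsection{Conclusion of the proof}

\begin{thm}\label{thm:bound}
Let $X$ be a minimal primitive symplectic variety of dimension $2n$. Every wall class $R$ of $X$ satisfies
\[
-q(R)\le 2^n\,n!\,c_X\,(2d_X)^{n-1}.
\]
\end{thm}

\begin{proof}
For a divisorial contraction use Proposition~\ref{prop:div}. For a small one, put $K=2^nn!\,c_X(2d_X)^n$. Proposition~\ref{prop:small} with $\theta_m=(2d_X)^{-m}$ gives
\[
(-2d_X\,q(R))^{n-m}\le K
\]
for some $m<n$. Lemma~\ref{lem:lattice}, applied to \eqref{eq:fujiki}, shows that $K\ge(2n-1)!!\,c_X(2d_X)^n\ge1$. Hence $-2d_X\,q(R)\le K$.
\end{proof}

\begin{rmk}
The constants $M$ and $\epsilon$ in the proof of Proposition~\ref{prop:wide} are not effective and depend on the singularities. They serve only to discard finitely many deformations. This is why they do not appear in the bound.
\end{rmk}

\section{Polarised varieties with given period}\label{sec:finite}

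The following proposition replaces the global Torelli theorem. A polarisation is understood as an ample class in $\NS$.

\begin{prop}\label{prop:finite}
Let $(Y_\lambda,h_\lambda)$ be a collection of polarised minimal primitive symplectic varieties of the same dimension $2n$ and the same Fujiki constant. Suppose that any two of the lattices $\Lambda_{Y_\lambda}$ are related by a Hodge isometry which matches the polarisations. Then the $(Y_\lambda,h_\lambda)$ fall into finitely many isomorphism classes.
\end{prop}

\begin{proof}
The volume $h_\lambda^{2n}$ is constant. By \cite[Thm.~1.1, Lem.~1.2]{Kollar}, a fixed multiple $Nh_\lambda$ is very ample. The $Y_\lambda$ are thus embedded with bounded degree. So there is a flat projective family $g\colon\mathcal Y\to Z$ over a scheme of finite type, with a relatively ample line bundle $\mathcal L$, in which $(Y_\lambda,Nh_\lambda)$ occurs as the fibre over a point $z_\lambda$.

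By noetherian induction we may assume that $Z$ is integral and that the points $z_\lambda$ are Zariski dense. It then suffices to show that the polarised fibres over some non-empty Zariski open subset are all isomorphic.

Shrink $Z$ so that it is smooth, the family is topologically locally trivial and has a fibrewise resolution, and all fibres have rational singularities \cite{Elkik}. The second cohomology of a fibre then injects into that of its resolution. Hence $R^2g_*\BZ$, modulo torsion, is a variation of Hodge structure with $h^{2,0}=1$.

Consider the flat form $(x,y)\mapsto\int xy\,c_1(\mathcal L)^{2n-2}$ on its primitive part. At each $z_\lambda$ it is the same positive multiple of $q$, by \eqref{eq:fujiki}. It is therefore non-degenerate and, by continuity, polarises the primitive part over all of $Z$. We obtain a period map from $Z$ to an arithmetic quotient of a type IV domain. This map is algebraic by Borel's theorem \cite{Borel}. It takes the same value at all $z_\lambda$, so it is constant.

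Fix one $z_\lambda\in Z$. By Theorem~\ref{thm:def}(iii), near $z_\lambda$ the family is induced by a map to $\Def(Y_\lambda)$. By Theorem~\ref{thm:def}(i) this map is constant. So the family is trivial near $z_\lambda$, and the same holds for $\mathcal L$ because $\h^1(Y_\lambda,\mathcal O)=0$. The set of points whose polarised fibre is isomorphic to the one at $z_\lambda$ is constructible. It contains a Euclidean open set, hence a non-empty Zariski open set.
\end{proof}

\section{The cone conjecture}\label{sec:cone}

\subsection{Minimal varieties}
Let $Y$ be a minimal primitive symplectic variety. A \emph{model} of $Y$ is a minimal primitive symplectic variety $Y'$ with a birational map to $Y$. We identify its lattice with $\Lambda_Y$ by Proposition~\ref{prop:bir}. By \cite{BCHM}, the ample cones of the models have dense union in $\Mov(Y)$. In particular, $\Mov(Y)\subset\overline{\CC}_Y$.

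Let $B$ be the bound of Theorem~\ref{thm:bound} for $Y$. The set
\[
\mathcal R=\{R\in\Lambda_Y^\vee\cap\NS(Y)_\BQ\mid -B\le q(R)<0\}
\]
contains the wall classes of every model. The next lemma is essentially \cite[Prop.~3.4]{MY}.

\begin{lem}\label{lem:cut}
Let $\Pi\subset\overline{\CC}_Y$ be a rational polyhedral cone. Only finitely many $R\in\mathcal R$ take both signs on $\Pi$.
\end{lem}

\begin{proof}
Fix finitely many integral generators of $\Pi$. If $R$ takes both signs, there are two generators $x,y$ with $\xi=x\cdot R>0$ and $\eta=y\cdot R<0$. They span a plane of signature $(1,1)$, and $q(x,y)>0$. The projection $R'$ of $R$ to this plane satisfies
\[
-q(R')=\frac{\xi^2q(y)+2|\xi\eta|\,q(x,y)+\eta^2q(x)}{q(x,y)^2-q(x)q(y)} .
\]
The orthogonal complement of the plane in $\NS(Y)_\BR$ is negative definite. So both $-q(R')$ and $-q(R-R')$ lie between $0$ and $B$. As $\xi$ and $\eta$ are non-zero integers, they are bounded. Hence $R$ lies in a bounded subset of a lattice.
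\end{proof}

\begin{prop}\label{prop:minimal}
Let $(\CK,\Gamma)$ be either $(\Nef(Y),\Aut(Y))$ or $(\Mov(Y),\PsAut(Y))$. There is a rational polyhedral cone $\Pi\subset\CK$ whose $\Gamma$-translates cover the interior of $\CK$. Moreover, the models of $Y$ fall into finitely many isomorphism classes of varieties.
\end{prop}

\begin{proof}
Let $G$ be the group of isometries of $\NS(Y)$ which preserve $\CC_Y$ and act trivially on the discriminant group. They extend to Hodge isometries of $\Lambda_Y$, by the identity on $\NS(Y)^\perp$, and they preserve $\mathcal R$. By reduction theory \cite[Ch.~II]{AMRT}, the $G$-translates of a rational polyhedral cone in $\overline{\CC}_Y$ cover $\CC_Y$. Using Lemma~\ref{lem:cut}, subdivide this cone into rational polyhedral cones $\Pi_1,\dots,\Pi_l$ of full dimension on which no element of $\mathcal R$ takes both signs. Choose an integral class $h_i$ in the interior of each $\Pi_i$.

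Suppose that $g\Pi_i$, with $g\in G$, meets the interior of $\CK$. Then it meets $\Amp(Y')$ for some model $Y'$, where we take $Y'=Y$ if $\CK=\Nef(Y)$. Each wall class of $Y'$ is positive somewhere on $g\Pi_i$, hence non-negative on all of it. By Lemma~\ref{lem:nef}(ii) we have $g\Pi_i\subset\Nef(Y')\subset\CK$, and $gh_i$ is ample on $Y'$.

For fixed $i$, Proposition~\ref{prop:finite} applies to the polarised varieties $(Y',gh_i)$. An isomorphism between two of them is an element of $\Gamma$. So the classes $gh_i$ which arise in this way lie in finitely many $\Gamma$-orbits. Let $P_i$ be a finite set of representatives.

The stabiliser of $h_i$ in $\mathrm O(\NS(Y))$ is finite. Hence only finitely many cones $g'\Pi_i\subset\CK$ have $g'\in\mathrm O(\NS(Y))$ and $g'h_i\in P_i$. Let $\Pi$ be the sum of all these cones, for all $i$. Every $g\Pi_i$ which meets the interior of $\CK$ has a $\Gamma$-translate inside $\Pi$. This proves the first assertion.

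The ample cone of any model $Y'$ meets some $g\Pi_i$. So $Y'$ underlies one of the finitely many polarised varieties found above for $\CK=\Mov(Y)$.
\end{proof}

\subsection{Arbitrary singularities}
We pass to a contraction of $Y$ by restricting to a face, as in \cite[Sec.~4]{Looijenga}.

\begin{lem}\label{lem:face}
In the situation of Proposition~\ref{prop:loo}, let $\mathcal F$ be a face of $\CK$ which spans a rational subspace, and let $\Gamma_{\mathcal F}$ be its stabiliser. Then the $\Gamma_{\mathcal F}$-translates of some rational polyhedral cone in $\mathcal F$ cover the relative interior $\mathcal F^\circ$.
\end{lem}

\begin{proof}
We have $\mathcal F^\circ\subset\CK^+=\Gamma\cdot\Pi$. Each intersection $\gamma\Pi\cap\mathcal F$ has the form $\gamma\Pi'$ for one of the finitely many faces $\Pi'$ of $\Pi$. Suppose that $\gamma\Pi'$ and $\gamma'\Pi'$ both lie in $\mathcal F$ and meet $\mathcal F^\circ$. Their relative interiors then lie in $\mathcal F^\circ$. So $\gamma'\gamma^{-1}$ maps a point of $\mathcal F^\circ$ into $\mathcal F^\circ$, and hence stabilises $\mathcal F$. Choose one such translate for each $\Pi'$ which has one, and take their sum.
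\end{proof}

\begin{thm}\label{thm:cone}
Let $X$ be a projective primitive symplectic variety.
\begin{enumerate}
\item The group $\Aut(X)$ acts on $\Nef(X)^+$ with a rational polyhedral fundamental domain.
\item If $X$ is $\BQ$-factorial, then $\PsAut(X)$ acts on $\Mov(X)^+$ with a rational polyhedral fundamental domain.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\mu\colon Y\to X$ be a $\BQ$-factorial terminalisation \cite[Cor.~1.4.3]{BCHM}. Then $Y$ is a minimal primitive symplectic variety. By Proposition~\ref{prop:minimal}, Lemma~\ref{lem:face} and Proposition~\ref{prop:loo}, it suffices to check two things. The cone of $X$ must pull back to a face of the corresponding cone of $Y$, and the stabiliser of this face must descend to $X$.

For (i), the cone $\mu^*\Nef(X)$ is the face of $\Nef(Y)$ on which all curves contracted by $\mu$ vanish. An automorphism of $Y$ which preserves this face permutes those curves, so it descends to $X$.

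For (ii), let $E_1,\dots,E_e$ be the exceptional prime divisors of $\mu$. By \eqref{eq:fujiki}, they are exactly the prime divisors orthogonal to $N=\mu^*\NS(X)_\BR$. As $X$ is $\BQ$-factorial, $N$ is their orthogonal complement in $\NS(Y)_\BR$. The function $q(E_i,-)$ is positive on the ample cone of every model, so it is non-negative on $\Mov(Y)$. Therefore $\mathcal F=\Mov(Y)\cap N$ is a face.

Pushing forward shows that $\mathcal F\subset\mu^*\Mov(X)$. Conversely, let $x$ be ample on a small $\BQ$-factorial modification $X'$ of $X$. Such classes are dense in $\Mov(X)$ by \cite{BCHM}. A $\BQ$-factorial terminalisation $\mu'\colon Y'\to X'$ is a model of $Y$, and its exceptional divisors are the proper transforms of the $E_i$. The nef class $\mu'^*x$ is orthogonal to them and pushes forward to $x$, so it equals $\mu^*x$. Thus $\mathcal F=\mu^*\Mov(X)$.

A pseudo-automorphism of $Y$ which preserves $\mathcal F$ preserves $N$ and permutes the $E_i$. It therefore induces a pseudo-automorphism of $X$, with the same action on $N\cong\NS(X)_\BR$.
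\end{proof}

The last assertion of Proposition~\ref{prop:minimal}, applied to $Y$, gives the following.

\begin{cor}\label{cor:models}
A projective primitive symplectic variety is birational to only finitely many minimal primitive symplectic varieties, up to isomorphism.\qed
\end{cor}

\section{A linear bound and examples}\label{sec:linear}

\subsection{Two hyperbolic planes}
So far we have used only that intersection numbers are integers. The integrality of Riemann--Roch numbers gives a better estimate for $\nu$.

\begin{thm}\label{thm:linear}
Let $X$ be a minimal primitive symplectic variety of dimension $2n$ such that $\Lambda_X$ contains $U^{\oplus2}$. Every wall class $R$ of $X$ satisfies
\[
-q(R)\le 2n\max(1,\sqrt{c_X}).
\]
\end{thm}

\begin{proof}
Suppose first that the contraction is divisorial. By \cite{LMP}, the reflection in a prime exceptional divisor preserves $\Lambda_X$. Applying it to a class of degree one on $R$ shows that $2R/q(R)\in\Lambda_X$. As $R$ is primitive in $\Lambda_X^\vee$, we get $-q(R)\le2$.

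Now let the contraction be small, and take $t,m,j,k,\nu$ as in Proposition~\ref{prop:identity}. We claim that $\nu\ge(2m-1)!!$.

Identify $U^{\oplus2}$ with the integral $2\times2$ matrices, with twice the determinant as quadratic form. By the Smith normal form, every vector in it is orthogonal to a copy of $U$. Applying this to the projection of $R$, we find a decomposition $\Lambda=U\oplus U^\perp$ with $U\subset R^\perp$. Choose $A\in U^\perp$ with $A\cdot R=1$, and put $L=-A$. For $H\in U$ consider
\[
\chi(H)=\int_{W_t}e^{p^*H}\,(e^{p^*A}-1)^j\,\bigl((e^{p^*L}-1)^k-(e^{p_+^*L}-1)^k\bigr)\operatorname{td}(W_t).
\]
This is the Riemann--Roch number of a virtual sum of topological line bundles, so it is an integer \cite{AH}.

Put $A'=A-\omega\in R^\perp$. Then $p^*A=f^*A'+a$ and $p_+^*A=f^*A'-b$, and $q(H,A')=0$. Apply Lemma~\ref{lem:fujiki} to $H+zA'$ and compare coefficients of $z$. This shows that $\chi(H)$ is a polynomial in $q(H)$. By \eqref{eq:identity}, its leading term is $\nu\,q(H)^m/(2m)!$. The number $q(H)/2$ takes every integer value on $U$, and an integer-valued polynomial of degree $m$ has leading coefficient in $\frac1{m!}\BZ$. Hence $2^m\nu/(2m)!\ge1/m!$, which is the claim.

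Proposition~\ref{prop:small} with $\theta_m=(2m-1)!!$ now yields
\begin{equation}\label{eq:refined}
(-q(R))^{n-m}\le 2^{n-m}\,\frac{n!}{m!}\,c_X\le(2n)^{n-m}c_X
\end{equation}
for some $m\le n-2$. The theorem follows.
\end{proof}

\subsection{Examples}

\begin{example}
Consider the Mukai flop of a Lagrangian $\BP^n$ in a manifold of $\mathrm{K3}^{[n]}$-type. The divisor $F$ in the proof of Proposition~\ref{prop:identity} is the incidence variety of points and hyperplanes in $\BP^n$. One finds $m=0$ and $j=k=n$. The first inequality in \eqref{eq:refined} reads $(-q(R))^n\le2^nn!$, while the true value is $-q(R)=(n+3)/2$. For $n=2$ this is $25/4\le8$. Thus our constants are not optimal, but Theorem~\ref{thm:linear} loses less than a factor of four for this deformation type.
\end{example}

\begin{example}
Let $S$ be a projective K3 surface and let $v=kw$ be a Mukai vector, where $w$ is primitive, $k\ge2$, $w^2\ge2$ and $(k,w^2)\ne(2,2)$. For a generic polarisation, the moduli space $M_v$ of semistable sheaves has dimension $2n=v^2+2$. It is locally factorial and terminal, and it has no symplectic resolution \cite{KLS}. Its lattice is $v^\perp$, which contains $U^{\oplus2}$, and its Fujiki constant is $1$ in our normalisation \cite{PR}. By Theorem~\ref{thm:linear}, every wall class on a minimal locally trivial deformation of $M_v$ satisfies
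\[
q(R)\ge-(v^2+2).
\]
This includes the deformations which are not moduli spaces of sheaves.
\end{example}

\end{document}
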